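\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem*{mainA}{Theorem 1}
\newtheorem*{mainB}{Theorem 2}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}

\newcommand{\kk}{\Bbbk}
\newcommand{\0}{\mathbf{0}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\CC}{\mathcal{C}}
\DeclareMathOperator{\Hom}{Hom}

\title{A polynomial bound for the M\"obius function\\ of a Cohen--Macaulay lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the top homology of a lattice with $n$ elements has dimension at most $n^{16}$. The M\"obius function of a Cohen--Macaulay lattice is therefore bounded by a fixed power of its size, whatever the rank. The exponent can be lowered to $4$ for semimodular lattices, and to the optimal value $2$ for geometric lattices of bounded rank. We also bound the size of the cellular complex of a graded lattice.
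\end{abstract}

\section*{Introduction}

The M\"obius number $\mu(L)=\mu(\0,\1)$ of a finite bounded poset $L$ is the reduced Euler characteristic of its proper part $L\setminus\{\0,\1\}$. It can be exponentially large, even for Cohen--Macaulay posets: stacking $m$ antichains of size three gives $|\mu|=2^m$ with $3m+2$ elements. The extremal problem for posets was studied by Ziegler \cite{Ziegler}. For lattices it is a long-standing open problem, recorded by Stanley in the exercises to \cite[Chapter 3]{Stanley}. Lattices of subspaces with $n$ elements have $|\mu|\geq n^{2-\varepsilon}$, while the best upper bounds known to us are quasi-polynomial, of the form $n^{O(\log n)}$. See \cite{GMPST}, where the question arises as one about the size of inclusion-exclusion formulas. We know of no earlier polynomial bound even for geometric lattices.

The same numbers appear in the cellular cohomology of Everitt and Turner \cite{ET}. There the nerve of a graded poset is replaced by a smaller complex, filtered by corank and made from one group $A_x$ for each element $x$. In the cases where this complex computes higher limits, the rank of $A_x$ is $|\mu(x,\1)|$. The two subjects thus share a question: are these groups of polynomial size when the poset is a lattice? We show that they are.

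\begin{mainA}
Let $L$ be a lattice with $n$ elements whose longest chains have length $r\geq 2$. Then over any field $\kk$,
$$
\dim\widetilde H_{r-2}(L\setminus\{\0,\1\};\kk)\leq n^{16}.
$$
In particular, if $L$ is Cohen--Macaulay over some field, then $|\mu(L)|\leq n^{16}$.
\end{mainA}

This settles the question of polynomial growth for Cohen--Macaulay lattices, and so for pure shellable, supersolvable and semimodular ones. It does not settle it for all lattices, as we control only the homology of top degree. Remark \ref{rem:open} locates the obstacle.

The theorem cannot be proved by counting maximal chains, since a Boolean lattice has $2^r$ elements and $r!$ of them. We proceed in two stages. In Section \ref{sec:halving} an inequality between the dimensions of spaces of cycles lets us pass from corank $r$ to corank about $r/2$. Repeating this bounds the homology by the number of chains whose coranks are roughly $r/2,r/4,r/8,\ldots$. In Section \ref{sec:count} an entropy argument shows that much of the information in such a chain can be stored in just two elements of the lattice.

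With more structure the exponent improves.

\begin{mainB}
Let $L$ be a lattice with $n$ elements.
\begin{enumerate}
\item[(i)] If $L$ is upper or lower semimodular, then $|\mu(L)|\leq n^4$.
\item[(ii)] If $L$ is geometric of rank $r\geq1$, then $|\mu(L)|\leq r!\,n^{2-2^{2-r}}$.
\end{enumerate}
\end{mainB}

So $|\mu(L)|=o(n^2)$ for geometric lattices of each fixed rank, and no exponent smaller than $2$ works for all ranks. Theorem 2 is proved in Section \ref{sec:examples}, which also has applications to polytopes, monomial ideals and higher limits.

\section{Cycles on the intervals of a lattice}\label{sec:cycles}

We begin with a description of top homology that behaves well on passing to intervals. Throughout, $L$ is a finite lattice with $n$ elements, not necessarily graded, and $\kk$ is a field. Logarithms are to base $2$.

\subsection{Definitions}

For $a\leq b$ in $L$, let $\ell(a,b)$ be the greatest length of a chain from $a$ to $b$. A \emph{flag} of $[a,b]$ is a chain
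$$
a=x_0<x_1<\cdots<x_\ell=b\qquad\text{with }\ell=\ell(a,b).
$$
Each $x_{i+1}$ covers $x_i$, and $\ell(x_i,x_j)=j-i$. In particular an element has the same position in all flags containing it. The segment from $x_i$ to $x_j$ is a flag of $[x_i,x_j]$, and replacing it by any other flag of $[x_i,x_j]$ gives a flag of $[a,b]$.

A \emph{panel} is the set of all flags that agree with a given one away from a given position $i$, where $0<i<\ell$.

\begin{definition}
A \emph{cycle} on $[a,b]$ is a function from the flags of $[a,b]$ to $\kk$ whose sum over every panel is zero. Write $Z(a,b)$ for the vector space of cycles. The \emph{support} of a cycle is the set of flags where it is non-zero.
\end{definition}

We have $Z(a,b)=\kk$ when $\ell\leq1$. When $\ell\geq2$, the flags correspond to the top-dimensional simplices of the order complex of the open interval $(a,b)$. The panel conditions say that the simplicial boundary vanishes, so
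\begin{equation}\label{eq:top}
Z(a,b)\cong\widetilde H_{\ell-2}((a,b);\kk).
\end{equation}

Let $z\in Z(a,b)$, and let $c\leq d$ lie on a flag of $[a,b]$. Fix the parts of this flag below $c$ and above $d$, and let the part between them vary. Then $z$ becomes a function on the flags of $[c,d]$, which is again a cycle. We call it a \emph{slice} of $z$ on $[c,d]$. It is non-zero if the flag we started from is in the support of $z$.

\subsection{The cellular complex}\label{sec:cellular}

Suppose for the moment that $L$ is graded, and let $P=L\setminus\{\1\}$. For $x\in P$ let $A_x$ be the abelian group generated by the flags of $[x,\1]$, with one relation for each panel, saying that its members sum to zero. For a presheaf $F$ on $P$, the cellular cochain complex of \cite[\S2]{ET} has terms
\begin{equation}\label{eq:cellular}
C^{j}(P;F)=\bigoplus_{\ell(x,\1)=j+1}A_x\otimes F(x).
\end{equation}
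Up to sign, its differential extends a flag downwards by one step and applies the map of $F$. The poset $P$ is \emph{cellular} if each open interval $(x,\1)$ has its reduced integral cohomology concentrated in degree $\ell(x,\1)-2$. The main theorem of \cite[\S3]{ET} says that $C^*(P;F)$ then computes the higher limits of $F$.

By definition $\Hom(A_x,\kk)=Z(x,\1)$. For constant coefficients, the matrix elements of the dual differential are, up to sign, the slicing maps $Z(x,\1)\to Z(x^+,\1)$ with $x^+$ covering $x$. These spaces and maps also appear in Section \ref{sec:halving}.

\subsection{Complements}

The following is a homological form of Weisner's theorem; compare the complementation formula of Bj\"orner and Walker \cite{BW}.

\begin{lemma}\label{lem:weisner}
Let $0\neq z\in Z(a,b)$.
\begin{enumerate}
\item[(i)] If $a\leq y<b$, then some flag in the support of $z$ has $x_1\not\leq y$.
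\item[(ii)] If $a<y\leq b$, then some flag in the support of $z$ has $x_{\ell-1}\not\geq y$.
\end{enumerate}
\end{lemma}

\begin{proof}
The two parts are dual, so we prove (i). For a flag in the support let $i<\ell$ be the largest index with $x_i\leq y$, and choose the flag so that $i$ is minimal. Suppose that $i>0$. The panel at position $i$ contains a second flag of the support, with entry $x_i'\neq x_i$. As $x_{i+1}$ covers both, we have $x_i\vee x_i'=x_{i+1}\not\leq y$, and hence $x_i'\not\leq y$. The second flag has index $i-1$, a contradiction.
\end{proof}

A \emph{complement} of $y$ in $[a,b]$ is an element $e$ with $e\wedge y=a$ and $e\vee y=b$. We will need to choose complements from a short list that does not depend on $y$.

\begin{lemma}\label{lem:family}
Let $0\neq z\in Z(a,b)$ and $\ell=\ell(a,b)$. There is a set $E(z)$ of $2^\ell$ elements, each lying on a flag in the support of $z$, that contains a complement of every $y\in[a,b]$. In particular $[a,b]$ has at least $2^\ell$ elements.
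\end{lemma}

\begin{proof}
If $\ell=0$ take $E(z)=\{a\}$. Otherwise let $p$ be the entry $x_1$ of a flag in the support. By Lemma \ref{lem:weisner}(ii) there is a flag in the support whose entry $c=x_{\ell-1}$ satisfies $p\not\leq c$. The slices $z'$ on $[p,b]$ and $z''$ on $[a,c]$ are non-zero, and these two intervals are disjoint and of length $\ell-1$. By induction we may put $E(z)=E(z')\cup E(z'')$.

Suppose that $p\not\leq y$, and let $e\in E(z')$ be a complement of $y\vee p$ in $[p,b]$. Then $e\vee y=e\vee p\vee y=b$. Also $e\wedge y\leq p$, so that $e\wedge y\leq p\wedge y=a$.

Suppose instead that $p\leq y$, so that $y\not\leq c$. Let $e\in E(z'')$ be a complement of $y\wedge c$ in $[a,c]$. Then $e\wedge y=e\wedge c\wedge y=a$. Also $e\vee y\geq c$, so that $e\vee y\geq c\vee y=b$.
\end{proof}

\section{Halving the corank}\label{sec:halving}

In this section we bound the dimension of a space of cycles by the number of chains with few, widely spaced members. The induction requires us to work with arbitrary subspaces of $Z(a,b)$.

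\subsection{The complex generated by a space of cycles}

Fix an interval $[a,b]$ of length $\ell$ and a subspace $V\subseteq Z(a,b)$. If $x$ lies on a flag of $[a,b]$, its \emph{corank} is $|x|=\ell(x,b)$. Let
$$
V_x\subseteq Z(x,b)
$$
be the span of all slices on $[x,b]$ of members of $V$. If $x$ lies on no flag put $V_x=0$. We have $V_a=V$, and slicing sends $V_x$ into $V_{x^+}$ whenever $x,x^+$ are consecutive on a flag. So when $L$ is graded and $b=\1$, the $V_x$ with $x<\1$ form a subcomplex of the dual of the cellular complex.

We measure the part in corank $j$ by
$$
w(x)=\dim V_x,\qquad F_j(V)=\sum_{|x|=j}\sqrt{w(x)}\qquad(0\leq j\leq\ell).
$$
If $V\neq0$ then all the $F_j(V)$ are positive, with $F_0(V)=1$ and $F_\ell(V)=\sqrt{\dim V}$.

\begin{lemma}\label{lem:lift}
Let $a\leq y<b$ and $1\leq j\leq\ell$. Then
$$
\sum_{|x|=j,\ x\leq y}\sqrt{w(x)}\leq F_{j-1}(V).
$$
\end{lemma}

\begin{proof}
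Let $x\leq y$ have corank $j$. Let $N(x)$ be the set of $x^+\not\leq y$ that follow $x$ on a flag of $[x,b]$. By Lemma \ref{lem:weisner}(i), the slicing map $V_x\to\bigoplus_{x^+\in N(x)}V_{x^+}$ is injective. Hence
$$
\sqrt{w(x)}\leq\sum_{x^+\in N(x)}\sqrt{w(x^+)}.
$$
Each $x^+\in N(x)$ has corank $j-1$ and satisfies $x^+\wedge y=x$. The sets $N(x)$ are therefore disjoint, and the result follows on summing over $x$.
\end{proof}

Now let $\ell\geq1$, and list the elements of corank $1$ as $y_1,\ldots,y_m$. Every flag passes through exactly one of them. Let $V^{(s)}\subseteq V$ consist of the cycles that vanish on all flags through $y_1,\ldots,y_{s-1}$. Let
$$
U_s\subseteq Z(a,y_s)
$$
be the space of slices on $[a,y_s]$ of the members of $V^{(s)}$. Then $U_s\cong V^{(s)}/V^{(s+1)}$, and so
\begin{equation}\label{eq:sum}
\dim V=\sum_s\dim U_s.
\end{equation}
Put $w_s(x)=\dim(U_s)_x$, which we take to be zero unless $x$ lies on a flag of $[a,y_s]$. If $w_s(x)>0$, then the corank of $x$ in $[a,y_s]$ is $|x|-1$.

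\begin{lemma}\label{lem:merge}
If $|x|\geq1$ then $\sum_s w_s(x)\leq w(x)$.
\end{lemma}

\begin{proof}
Filter $V_x$ in the same way, letting $V_x^{(s)}$ consist of the cycles that vanish on the flags of $[x,b]$ through $y_1,\ldots,y_{s-1}$. Suppose that $w_s(x)>0$. Then $V_x^{(s)}/V_x^{(s+1)}$ is isomorphic to the space of slices on $[x,y_s]$ of members of $V_x^{(s)}$.

The space $(U_s)_x$ is spanned by the slices on $[x,y_s]$ of cycles $z\in V^{(s)}$. Such a slice can be obtained by first slicing $z$ on $[x,b]$, which gives a member of $V_x^{(s)}$, and then slicing on $[x,y_s]$. Thus $\dim V_x^{(s)}/V_x^{(s+1)}\geq w_s(x)$. Now sum over $s$.
\end{proof}

\subsection{The halving inequality}

The two lemmas complement each other. An element below few of the $y_s$ is counted efficiently in its own corank. An element below many of them has large $w(x)$, which forces a large contribution in the next corank. The Cauchy--Schwarz inequality balances these effects.

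\begin{proposition}\label{prop:halving}
Let $0\neq V\subseteq Z(a,b)$ and $\ell=\ell(a,b)$. Then
$$
\sqrt{\dim V}\leq\prod_{j=0}^{\ell}F_j(V)^{\binom{\ell}{j}/2^{\ell}}.
$$
\end{proposition}

\begin{proof}
We use induction on $\ell$, with equality when $\ell=0$. Let $\ell\geq1$, and consider only those $s$ with $U_s\neq0$. For $1\leq j\leq\ell$ put
$$
G_{s,j}=\sum_x\frac{w_s(x)}{\sqrt{w(x)}},
$$
summing over the $x$ with $|x|=j$ and $w_s(x)>0$. By Lemma \ref{lem:merge} the denominators are non-zero, and
\begin{equation}\label{eq:G}
\sum_s G_{s,j}\leq F_j(V).
\end{equation}
Summing over the same $x$, all of which lie below $y_s$, the Cauchy--Schwarz inequality and Lemma \ref{lem:lift} give
$$
F_{j-1}(U_s)^2=\Bigl(\sum_x\sqrt{w_s(x)}\Bigr)^2\leq G_{s,j}\sum_x\sqrt{w(x)}\leq G_{s,j}\,F_{j-1}(V).
$$
Let $\beta_j=\binom{\ell-1}{j-1}/2^{\ell-1}$, so that $\beta_1+\cdots+\beta_\ell=1$. The inductive hypothesis for $U_s\subseteq Z(a,y_s)$ now yields
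$$
\dim U_s\leq\prod_{j=1}^{\ell}F_{j-1}(U_s)^{2\beta_j}\leq\prod_{j=1}^{\ell}\bigl(G_{s,j}\,F_{j-1}(V)\bigr)^{\beta_j}.
$$
Sum over $s$, and apply (\ref{eq:sum}), H\"older's inequality and (\ref{eq:G}) to obtain
$$
\dim V\leq\prod_{j=1}^{\ell}\bigl(F_j(V)\,F_{j-1}(V)\bigr)^{\beta_j}.
$$
The exponent of $F_j(V)$ on the right is $\beta_j+\beta_{j+1}=\binom{\ell}{j}/2^{\ell-1}$, where $\beta_0=\beta_{\ell+1}=0$. Taking square roots completes the proof.
\end{proof}

\subsection{Sparse chains}

Call a chain of $[a,b]$ \emph{$V$-supported} if it is contained in a flag on which some member of $V$ is non-zero. For $J\subseteq\{1,\ldots,\ell-1\}$, let $c_J(V)$ be the number of $V$-supported chains whose set of coranks is $J$. When $V\neq0$ these numbers are positive, and $c_\varnothing(V)=1$.

We define a probability measure $\mathbb P_\ell$ on the subsets of $\{1,\ldots,\ell-1\}$ recursively. For $\ell\leq1$ it is concentrated on $\varnothing$. For $\ell\geq2$, choose $j\in\{0,\ldots,\ell-1\}$ with probability
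$$
\pi_j=\binom{\ell}{j}\Big/(2^\ell-1).
$$
If $j=0$ put $J=\varnothing$. Otherwise put $J=\{j\}\cup J'$, where $J'$ is drawn from $\mathbb P_j$. Write $\mathbb E_\ell$ for expectation with respect to $\mathbb P_\ell$.

The mean of $j$ is $(\ell2^{\ell-1}-\ell)/(2^\ell-1)\leq\ell/2$. By induction on $\ell$ we get
\begin{equation}\label{eq:mean}
\mathbb E_\ell\Bigl(\sum_{i\in J}i\Bigr)\leq\sum_j\pi_j\cdot2j\leq\ell.
\end{equation}

\begin{proposition}\label{prop:sparse}
Let $0\neq V\subseteq Z(a,b)$ and $\ell=\ell(a,b)$. Then
$$
\log\dim V\leq2\,\mathbb E_\ell\bigl(\log c_J(V)\bigr).
$$
\end{proposition}

\begin{proof}
Both sides vanish if $\ell\leq1$, so let $\ell\geq2$. Since $F_\ell(V)=\sqrt{\dim V}$, we can move this factor to the left in Proposition \ref{prop:halving}, which gives
\begin{equation}\label{eq:pi}
\sqrt{\dim V}\leq\prod_{j=0}^{\ell-1}F_j(V)^{\pi_j}.
\end{equation}
We have $F_0(V)=1=c_\varnothing(V)$. For $1\leq j<\ell$, apply the inductive hypothesis to each non-zero $V_x$ with $|x|=j$, and then H\"older's inequality:
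$$
F_j(V)\leq\sum_x\prod_{J'}c_{J'}(V_x)^{\mathbb P_j(J')}
\leq\prod_{J'}\Bigl(\sum_x c_{J'}(V_x)\Bigr)^{\mathbb P_j(J')}.
$$
Adding $x$ to a $V_x$-supported chain gives a $V$-supported chain, so the last sum over $x$ is at most $c_{\{j\}\cup J'}(V)$. Substituting into (\ref{eq:pi}) and taking logarithms proves the result.
\end{proof}

\section{Counting chains}\label{sec:count}

It remains to bound the numbers $c_J$. We use Shannon entropy $H$, for which see \cite{CT}. Besides the chain rule, we need that conditioning does not increase entropy, and the following form of submodularity. If, given $T$, the variable $W$ is a function of $X_1$ and also a function of $X_2$, then
\begin{equation}\label{eq:submod}
H(X_1\mid T)+H(X_2\mid T)\geq H(X_1,X_2\mid T)+H(W\mid T).
\end{equation}
Using this inequality to count a set by its projections is familiar from Shearer's lemma \cite{CGFS}.

Let $\CC$ be a non-empty set of chains $\1=y_0>y_1>\cdots>y_m=\0$ in $L$, where $m\geq1$ is fixed. A \emph{$t$-tail} is a sequence $\tau=(y_t,\ldots,y_m)$ that is the final segment of a member of $\CC$.

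\begin{proposition}\label{prop:entropy}
Suppose that each $t$-tail $\tau=(y_t,\ldots,y_m)$ is given a set $S(\tau)\subseteq[y_t,\1]$. Suppose also that for $t\geq1$ each $x\in S(\tau)$ is given a list $\Lambda(x,\tau)$ of at most $\kappa_t$ elements of $S(\tau)$. Assume that:
\begin{enumerate}
\item[(a)] $\1\in S(\tau)$ for every $0$-tail $\tau$;
\item[(b)] if $(y,\tau)$ is a $(t-1)$-tail and $x\in S(y,\tau)$, then $x\in S(\tau)$, and $\Lambda(x,\tau)$ contains a complement of $y$ in $[y_t,x]$.
\end{enumerate}
Then $|\CC|\leq n^4(\kappa_1\cdots\kappa_m)^2$.
\end{proposition}

\begin{proof}
Choose $(Y_0,\ldots,Y_m)$ uniformly from $\CC$, and let $T_t=(Y_t,\ldots,Y_m)$. We construct random elements $A_t,B_t\in S(T_t)$ with $A_t\wedge B_t=Y_t$, such that the numbers $h_t=H(A_t,B_t\mid T_t)$ satisfy
\begin{equation}\label{eq:step}
h_t\geq h_{t-1}+\tfrac12H(Y_{t-1}\mid T_t)-\log\kappa_t\qquad(1\leq t\leq m).
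\end{equation}
Start with $A_0=B_0=\1$, so that $h_0=0$.

For the inductive step write $A,B,Y,T$ for $A_{t-1},B_{t-1},Y_{t-1},T_t$. Let $A'$ be the first entry of $\Lambda(A,T)$ that is a complement of $Y$ in $[Y_t,A]$, and let $I_A$ be its position in the list. Define $B'$ and $I_B$ in the same way. The elements $A,B,A',B'$ all lie in $S(T)$, and
$$
A'\wedge B=A'\wedge A\wedge B=A'\wedge Y=Y_t.
$$
Similarly $A\wedge B'=Y_t$. So both $(A',B)$ and $(A,B')$ are candidates for $(A_t,B_t)$.

Apply (\ref{eq:submod}) to
$$
X_1=(A',B,I_B),\qquad X_2=(A,B',I_A),\qquad W=(A',B').
$$
This is legitimate, because $B,I_B,T$ determine $B'$, and $A,I_A,T$ determine $A'$. Since $(X_1,X_2)$ determines $(A,B)$, which in turn determines $Y=A\wedge B$, we have
$$
H(X_1,X_2\mid T)\geq H(A,B\mid T)=H(Y\mid T)+h_{t-1}.
$$
Since $A=A'\vee Y$ and $B=B'\vee Y$, we have
$$
H(W\mid T)\geq H(W\mid Y,T)\geq H(A,B\mid Y,T)=h_{t-1}.
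$$
Each of $I_A,I_B$ has entropy at most $\log\kappa_t$. Therefore
$$
H(A',B\mid T)+H(A,B'\mid T)+2\log\kappa_t\geq2h_{t-1}+H(Y\mid T).
$$
Let $(A_t,B_t)$ be whichever of the two candidates has the larger entropy given $T$. Then (\ref{eq:step}) holds.

Finally, $\sum_tH(Y_{t-1}\mid T_t)=\log|\CC|$ by the chain rule, and $h_m\leq2\log n$. Summing (\ref{eq:step}) gives $2\log n\geq\frac12\log|\CC|-\sum_t\log\kappa_t$, as required.
\end{proof}

\begin{proposition}\label{prop:chains}
Let $r=\ell(\0,\1)\geq1$ and suppose that $V=Z(\0,\1)$ is non-zero.
\begin{enumerate}
\item[(i)] For each $J\subseteq\{1,\ldots,r-1\}$ we have $\log c_J(V)\leq4\log n+2r+2\sum_{j\in J}j$.
\item[(ii)] The number of $V$-supported flags is at most $(r!)^2n^4$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{(i).} Write $J\cup\{0,r\}=\{j_0<j_1<\cdots<j_m\}$. Let $\CC$ consist of the $V$-supported chains $y_0>\cdots>y_m$ with $|y_t|=j_t$, so that $|\CC|=c_J(V)$. For a $t$-tail $\tau$, let $S(\tau)$ be the set of $x\geq y_t$ such that $\{x\}\cup\tau$ is $V$-supported. Condition (a) and the first half of (b) are immediate.

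For each $\tau$ and $x\in S(\tau)$, fix a cycle in $V$ and a flag in its support containing $\{x\}\cup\tau$. These give a non-zero slice $z$ on $[y_t,x]$, an interval of length at most $j_t$. Any element on a flag in the support of $z$ belongs to $S(\tau)$. So by Lemma \ref{lem:family} the list $\Lambda(x,\tau)=E(z)$ satisfies (b), with $\kappa_t=2^{j_t}$. Now apply Proposition \ref{prop:entropy}.

\emph{(ii).} Here $j_t=t$, and we use the same sets $S(\tau)$ and slices $z$ with shorter lists. If $x=y_t$ the empty list will do. Otherwise Lemma \ref{lem:weisner}(ii), applied repeatedly, gives penultimate entries $c_1,c_2,\ldots$ of flags in the support of $z$ such that
$$
x>c_1>c_1\wedge c_2>\cdots>c_1\wedge\cdots\wedge c_s=y_t.
$$
Thus $s\leq t$. The element $y$ of (b) covers $y_t$, so $y\not\leq c_i$ for some $i$. As $x$ covers $c_i$, this $c_i$ is a complement of $y$ in $[y_t,x]$. Hence we may take $\kappa_t=t$.
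\end{proof}

\begin{theorem}\label{thm:main}
Let $L$ be a lattice with $n$ elements whose longest chains have length $r\geq2$. Then over any field $\kk$,
$$
\dim\widetilde H_{r-2}(L\setminus\{\0,\1\};\kk)\leq n^{16}.
$$
In particular, if $L$ is Cohen--Macaulay over some field, then $|\mu(L)|\leq n^{16}$.
\end{theorem}

\begin{proof}
By (\ref{eq:top}) the homology group is $V=Z(\0,\1)$, which we may assume is non-zero. Propositions \ref{prop:sparse} and \ref{prop:chains}(i), together with (\ref{eq:mean}), give
$$
\log\dim V\leq2\,\mathbb E_r\Bigl(4\log n+2r+2\sum_{j\in J}j\Bigr)\leq8\log n+8r.
$$
By Lemma \ref{lem:family} we have $r\leq\log n$, so that $\dim V\leq n^{16}$.

The number $\mu(L)$ is the reduced Euler characteristic of $L\setminus\{\0,\1\}$ over any field. If $L$ is Cohen--Macaulay over $\kk$, then all reduced homology over $\kk$ lies in degree $r-2$, and so $|\mu(L)|=\dim V$.
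\end{proof}

The second assertion uses only that the homology of $L\setminus\{\0,\1\}$ is concentrated in top degree. No hypothesis on the smaller intervals is needed.

\begin{remark}\label{rem:open}
The argument relies on the fact that a non-zero slice of a top cycle is never a boundary. In lower degrees a slice of a non-trivial class can bound in its interval, and then the conclusion of Lemma \ref{lem:weisner} may fail for it. We do not know if $|\mu(L)|$ is polynomially bounded for all lattices, and we do not expect the exponent $16$ to be sharp.
\end{remark}

\section{Examples}\label{sec:examples}

We first treat two classes for which the exponent can be lowered, and then give some applications. Semimodular lattices are Cohen--Macaulay \cite{Bjorner}, so for them $|\mu(L)|=\dim Z(\0,\1)$.

\subsection{Semimodular and geometric lattices}

A lattice is \emph{lower semimodular} if $x$ covers $x\wedge c$ whenever $x\vee c$ covers $c$, and \emph{upper semimodular} if its dual is lower semimodular. It is \emph{geometric} if it is upper semimodular and every element is a join of atoms. The intervals of a geometric lattice are geometric.

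\begin{lemma}\label{lem:lym}
Let $L$ be geometric of rank $r\geq1$. For an atom $p$ let $D(p)$ be the number of coatoms $c$ with $p\not\leq c$. Then each $D(p)$ is positive, and $\sum_p1/D(p)\leq r$.
\end{lemma}

\begin{proof}
There is an injection $p\mapsto c_p$ from atoms to coatoms with $p\not\leq c_p$. This goes back to Greene \cite{Greene}, and we include a proof. It suffices to show that the matrix of the relation $p\not\leq c$, with rows indexed by the atoms, has linearly independent rows over $\mathbb Q$.

Given rationals $\lambda_p$, put $g(x)=\sum_{p\not\leq x}\lambda_p$, and suppose that $g$ vanishes on the coatoms. An element $x$ of corank at least $2$ has $s\geq2$ covers $x'$. Each atom not below $x$ lies below exactly one of them, so that $\sum_{x'}g(x')=(s-1)g(x)$. By induction on corank, $g$ vanishes everywhere. Thus $\lambda_p=g(\0)-g(p)=0$ for all $p$.

Now order the coatoms uniformly at random, in the manner of Lubell \cite{Lubell}. Call $p$ \emph{good} if $c_p$ comes first among the coatoms not above $p$. This happens with probability $1/D(p)$. List the good atoms as $p_1,\ldots,p_s$, in the order of their coatoms. Then $p_j\leq c_{p_i}$ for $j>i$, while $p_i\not\leq c_{p_i}$. Hence the joins $p_i\vee\cdots\vee p_s$ are distinct, and $s\leq r$. Taking expectations gives the result.
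\end{proof}

\begin{theorem}\label{thm:semi}
Let $L$ be a lattice with $n$ elements.
\begin{enumerate}
\item[(i)] If $L$ is upper or lower semimodular, then $|\mu(L)|\leq n^4$.
\item[(ii)] If $L$ is geometric of rank $r\geq1$, then $|\mu(L)|\leq r!\,n^{2-2^{2-r}}$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{(i).} By duality we may take $L$ to be lower semimodular, of rank $r\geq1$. Fix a coatom $c(y)\geq y$ for each $y<\1$. Let $\CC$ be the set of flags $\1=y_0>\cdots>y_r=\0$ with $y_{t-1}\not\leq c(y_t)$ for all $t$. Applying Lemma \ref{lem:weisner}(i) to a non-zero cycle and its successive slices shows that the cycle is non-zero on some member of $\CC$. Thus $\dim Z(\0,\1)\leq|\CC|$, and we may assume that $\CC$ is non-empty.

In Proposition \ref{prop:entropy} take $S(\tau)=[y_t,\1]$, and let $\Lambda(x,\tau)$ consist of the single element $e=x\wedge c(y_t)$. Let $(y,\tau)$ be a tail and $x\geq y$. Then $x\not\leq c(y_t)$, so $x$ covers $e$ by semimodularity. As $y\not\leq e$ and $y$ covers $y_t$, we get $e\vee y=x$ and $e\wedge y=y_t$. So (b) holds with all $\kappa_t=1$, and $|\CC|\leq n^4$.

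\emph{(ii).} For an atom $p$ let $n_p=|[p,\1]|$. For $x\geq p$ let $D_x(p)$ be the number of $e\not\geq p$ that are covered by $x$. Such an $e$ determines $x=e\vee p$, so $\sum_{x\geq p}D_x(p)\leq n$. By the Cauchy--Schwarz inequality,
$$
n_p^2\leq n\sum_{x\geq p}\frac1{D_x(p)}.
$$
Sum over $p$, and apply Lemma \ref{lem:lym} to each interval $[\0,x]$ with $x\neq\0$. This gives
\begin{equation}\label{eq:squares}
\sum_pn_p^2\leq rn^2.
\end{equation}

Let $\gamma_r=2-2^{2-r}$, so that $\gamma_1=0$ and $\gamma_r=1+\gamma_{r-1}/2$. The claim is clear for $r=1$. For $r\geq2$ put $\gamma=\gamma_{r-1}$. A cycle is determined by its slices on the intervals $[p,\1]$, and there are at most $n$ atoms. By induction, H\"older's inequality and (\ref{eq:squares}),
$$
\dim Z(\0,\1)\leq(r-1)!\sum_pn_p^{\gamma}\leq(r-1)!\,(rn^2)^{\gamma/2}\,n^{1-\gamma/2}\leq r!\,n^{\gamma_r}.\qedhere
$$
\end{proof}

The lattice of subspaces of $\mathbb F_q^r$ has $|\mu|=q^{\binom r2}$. For fixed $r$ and growing $q$, its size is of order $q^{\lfloor r^2/4\rfloor}$. So the exponent in (ii) is exact for $r=2$ and $r=3$, and for even $r$ it cannot be smaller than $2-2/r$.

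The Orlik--Solomon algebra of a geometric lattice has dimension $\sum_x|\mu(\0,x)|$; see \cite[Chapter 3]{OT}. By (i), a matroid with $n$ flats has an Orlik--Solomon algebra of dimension at most $n^5$.

\subsection{Polytopes}

The face lattice of a $d$-polytope has length $d+1$, and all of its panels have two members. Over $\mathbb F_2$ the constant function $1$ is therefore a cycle, and every flag is supported. Proposition \ref{prop:chains}(ii) gives the following, in which the exponent does not depend on $d$.

\begin{corollary}
A $d$-polytope with $n$ faces, counting the empty face and the polytope itself, has at most $((d+1)!)^2\,n^4$ complete flags.
\end{corollary}

\subsection{Monomial ideals}

Let $I$ be a monomial ideal in a polynomial ring $R$ over $\kk$. Its \emph{lcm-lattice} consists of the least common multiples of the subsets of the minimal generators, ordered by divisibility. For $i\geq1$, the multigraded Betti number $\beta_{i,u}(R/I)$ vanishes unless $u\neq\0$ lies in this lattice. In that case it equals $\dim\widetilde H_{i-2}((\0,u);\kk)$ by \cite[Theorem 2.1]{GPW}.

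\begin{corollary}
Suppose that $I$ has a linear resolution, and that its lcm-lattice has $n$ elements. Then every multigraded Betti number of $R/I$ is at most $n^{16}$, and their sum is at most $n^{17}$.
\end{corollary}

\begin{proof}
Let $I$ be generated in degree $d$, and let $\beta_{i,u}\neq0$ with $i\geq1$. Then $\deg u=d+i-1$, so that $\ell(\0,u)\leq i$. Non-zero homology in degree $i-2$ forces $\ell(\0,u)=i$. Thus $\beta_{i,u}=\dim Z(\0,u)\leq n^{16}$ by Theorem \ref{thm:main}. Each $u$ occurs for at most one $i$, which gives the bound on the sum.
\end{proof}

\subsection{Higher limits}

We end by returning to the cellular complex. The nerve of a lattice can have superpolynomially many simplices, as the Boolean lattices show, but the cellular complex is always small.

\begin{corollary}
Let $L$ be a graded lattice with $n$ elements and let $P=L\setminus\{\1\}$. Let $F$ be a presheaf of $\kk$-vector spaces on $P$, each of dimension at most $d$. Then $C^*(P;F)$ has total dimension at most $dn^{17}$. If $P$ is cellular, then
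$$
\sum_i\dim\,{\varprojlim}^{\,i}_P\,F\leq dn^{17}.
$$
\end{corollary}

\begin{proof}
We have $\dim(A_x\otimes\kk)=\dim Z(x,\1)\leq n^{16}$ by Theorem \ref{thm:main}, so the first assertion follows from (\ref{eq:cellular}). The second then follows from the theorem of \cite{ET} recalled in \S\ref{sec:cellular}.
\end{proof}

\end{document}
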